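\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{udefinition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\CL}{\mathfrak{C}(0)}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\res}{\mathbin{\llcorner}}
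\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\cov}{N}
\numberwithin{equation}{section}

\begin{document}

\title[Local approximation by uniform measures]{Local approximation by uniform measures: singular sets in arbitrary codimension and the classification of 3-uniform measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed sets in $\RR^n$ that are locally well approximated by supports of $m$-uniform measures, such as supports of $m$-asymptotically optimally doubling measures. In every codimension, we show that the singular set has upper Minkowski dimension, and locally Assouad dimension, at most $m-3$. In codimension one the singular set is a topological manifold. When $m=3$ it is discrete in every codimension. The last result follows from a classification of 3-uniform measures: each is a multiple of surface measure on a cone over a distance symmetric union of 2-spheres, and each $\RR^n$ contains only finitely many such cones up to isometry.
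\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about the points at which the support of an asymptotically optimally doubling measure fails to be flat. The measures and their models are the following.

\begin{udefinition} Let $\mu$ be a nonzero Radon measure on $\RR^n$.
\begin{itemize}
\item $\mu$ is \emph{$m$-uniform} if there is $c>0$ such that $\mu(B(x,r))=cr^m$ for all $x\in\spt\mu$ and $r>0$.
\item $\mu$ is \emph{$m$-asymptotically optimally doubling} if $\mu(B(x,\tau r))/\mu(B(x,r))\to\tau^m$ as $r\downarrow0$, uniformly for $\tau\in[1/2,1]$ and for $x$ in compact subsets of $\spt\mu$.
\end{itemize}
\end{udefinition}

Write $\cU(n,m)$ for the class of supports of $m$-uniform measures that contain the origin, and $\cG(n,m)$ for the Grassmannian. The support of an $m$-asymptotically optimally doubling measure is locally bilaterally well approximated by $\cU(n,m)$ in the sense of Badger and Lewis \cite{BL}; see \cite{KT}, \cite[Theorem 3.8]{Lewis}, and \cite[\S3]{Nimer2}. The \emph{singular set} $\sing A$ of a closed set $A$ with this property consists of the points at which some tangent set of $A$ is not an $m$-plane. What is known about $\sing A$ depends on what is known about the models.

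\begin{example}[$m\leq2$: planes] Preiss \cite{Preiss} proved that 1-uniform and 2-uniform measures are flat. In these dimensions there are no singular points.
\end{example}

\begin{example}[$m=n-1$: the light cone] \label{ex:KP} Kowalski and Preiss \cite{KP} proved that each set in $\cU(n,n-1)$ is a hyperplane or is congruent to $\{x_1^2+x_2^2+x_3^2=x_4^2\}\times\RR^{n-4}$. From this, Badger and Lewis \cite[Theorem 9.1]{BL} deduced that the singular set of an $(n-1)$-asymptotically optimally doubling measure is closed, is locally \emph{unilaterally} well approximated by $\cG(n,n-4)$, and has upper Minkowski dimension at most $n-4$. Finer results under a H\"older rate of convergence appear in \cite{DKT,PTT,Lewis}; in particular, Lewis \cite{Lewis} described the singular points in $\RR^4$.
\end{example}

\begin{example}[$3\leq m\leq n-2$: no classification] Nimer proved that the singular set has \emph{Hausdorff} dimension at most $m-3$, first for $m$-uniform measures \cite{Nimer1} and then for a class that includes the asymptotically optimally doubling measures \cite{Nimer2}. Tejeda \cite{Tejeda} gave an anisotropic version. The Minkowski estimate of \cite{BL} does not apply directly, because it requires a uniform covering bound for the singular sets of all the models.
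\end{example}

\begin{example}[$m=3$: Nimer's cones] \label{ex:N} Call a set $T=\{t_1,\dots,t_N\}\subset\RR^{n-3}$ \emph{distance symmetric} if, for every $i$, we have $|t_i|^2=N-1$ and the numbers $|t_i-t_j|^2/4$ ($1\leq j\leq N$) are $0,1,\dots,N-1$ in some order. Put
$$C_T=\{(y,|y|t):y\in\RR^3,\ t\in T\}\subset\RR^n.$$
Thus $T=\{0\}$ gives a plane and $T=\{\pm1\}$ gives the light cone. Up to normalization these are the cones of Nimer \cite{Nimer3}. She showed that they support 3-uniform measures, constructed infinitely many of them as $n$ varies, and proved that they account for all \emph{conical} 3-uniform measures in $\RR^5$. That work leaves open the conical case for $n\geq6$ and the existence of nonconical 3-uniform measures for $n\geq5$.
\end{example}

Our aim is to remove the restriction on codimension from the theorem of Badger and Lewis and to strengthen its conclusions. Let $\cov(E,s)$ be the least number of closed balls of radius $s$ that cover $E$.

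\begin{theorem}[singular sets] \label{t:main} Let $3\leq m\leq n-1$. Let $A\subseteq\RR^n$ be closed and locally bilaterally well approximated by $\cU(n,m)$; for instance, let $A$ be the support of an $m$-asymptotically optimally doubling measure. Then $S=\sing A$ is closed, and the following hold.
\begin{enumerate}[(i)]
\item For every $\gamma>0$ there is $C=C(n,m,\gamma)$ with this property: for each compact $K\subseteq S$ there is $r_K>0$ such that
$$\cov(K\cap B(x,r),sr)\leq Cs^{-(m-3+\gamma)}\quad\text{for all }x\in K,\ 0<r\leq r_K,\ 0<s\leq1.$$
Hence compact subsets of $S$ have Assouad dimension at most $m-3$, and $S$ has upper Minkowski dimension at most $m-3$.
\item If $m\geq4$, then at every $x\in S$ outside a set of packing dimension at most $m-4$, some tangent set of $A$ is a rotation of $\RR^{m-3}\times C_T$, where $T\subset\RR^{n-m}$ is distance symmetric and $\#T\geq2$.
\item If $m=3$, then $S$ is discrete. For each $x\in S$, all tangent sets of $A$ at $x$ are rotations of a single cone $C_T$ with $\#T\geq2$.
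\item If $m=n-1\geq4$, then $S$ is locally bilaterally well approximated by $\cG(n,n-4)$. Hence $S$ is empty or is a topological manifold of dimension $n-4$.
\end{enumerate}
\end{theorem}

The product of $\RR^{m-3}$ with the light cone shows that the exponent $m-3$ is sharp for all $m$ and $n$. Parts (ii) and (iii) rest on the next theorem, which settles the classification problem for uniform measures in the first dimension where nonflat examples occur.

\begin{theorem}[3-uniform measures] \label{t:class} A Radon measure on $\RR^n$ is 3-uniform if and only if it is a positive multiple of $\cH^3$ restricted to an isometric image of $C_T$, for some distance symmetric $T\subset\RR^{n-3}$. For each $n$ there are finitely many such cones up to isometry.
\end{theorem}

We collect the published results that we need in \S2. The conical case of Theorem \ref{t:class} is proved in \S3, and the general case in \S\S4--5. In \S6 we give a dimension bound for unilaterally approximable sets that requires no covering hypothesis on the models. Theorem \ref{t:main} is proved in \S7, which closes with some open problems.

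The main tool is Preiss' asymptotic expansion of the Gaussian moments of a uniform measure. We regard the terms of the expansion as successive deformations of the tangent cone at infinity. They satisfy a linear equation, which on $C_T$ reduces to an identity between piecewise polynomial functions of one variable. Solving it shows that only translations occur. Directions orthogonal to the span of the cone are invisible at first order and need a separate positivity argument. When the tangent at infinity is a plane, the corresponding statement is Preiss' theorem that flatness at infinity implies flatness, of which Pigati \cite{Pigati} recently gave a new proof.

\begin{remark} We do not classify $m$-uniform measures for $4\leq m\leq n-2$, and in that range we do not prove that any part of $S$ is a manifold.
\end{remark}

\section{Approximability and uniform measures}

Balls $B(x,r)$ are closed, and a rotation is any orthogonal map. Let $\CL$ be the space of closed subsets of $\RR^n$ containing $0$, with the Attouch--Wets topology. It is compact and metrizable. A \emph{pseudotangent set} of a closed set $A$ at $x\in A$ is a limit of $(A-x_i)/r_i$, where $x_i\in A$, $x_i\to x$, and $r_i\to0$. It is a \emph{tangent set} if $x_i=x$ for all $i$. Numbered references to \cite{BL} follow the arXiv version of September 2014.

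\begin{definition}[approximability, \cite{BL}] A \emph{local approximation class} is a nonempty dilation invariant family $\cS\subseteq\CL$. Put $d^{x,r}(A,B)=r^{-1}\sup_{a\in A\cap B(x,r)}\dist(a,B)$ and
$$\beta^\cS_A(x,r)=\inf_{Z\in\cS}d^{x,r}(A,x+Z),\quad \Theta^\cS_A(x,r)=\inf_{Z\in\cS}\max\{d^{x,r}(A,x+Z),d^{x,r}(x+Z,A)\}.$$
We say that $A$ is \emph{locally (bilaterally) well approximated by $\cS$} if $\Theta^\cS_A(x,r)\to0$ as $r\downarrow0$, uniformly on compact subsets of $A$.
\end{definition}

\begin{lemma}[{\cite[\S4]{BL}}] \label{l:BL} Let $\cS$ be a closed local approximation class and let $A$ be closed.
\begin{enumerate}[(i)]
\item $\Theta^\cS_A(x,r)\leq(s/r)\Theta^\cS_A(x,s)$ whenever $r\leq s$.
\item If $A_i\to A$ in $\CL$ and $t>1$, then
$$t^{-1}\limsup_{i}\Theta^\cS_{A_i}(0,r/t)\leq\Theta^\cS_A(0,r)\leq t\liminf_{i}\Theta^\cS_{A_i}(0,tr).$$
\item If $0\in A$, then $A\in\cS$ if and only if $\Theta^\cS_A(0,r)=0$ for all $r>0$.
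\item All tangent sets of $A$ at $x$ lie in $\cS$ if and only if $\lim_{r\downarrow0}\Theta^\cS_A(x,r)=0$. At least one lies in $\cS$ if $\liminf_{r\downarrow0}\Theta^\cS_A(x,r)=0$.
\item $A$ is locally well approximated by $\cS$ if and only if all its pseudotangent sets lie in $\cS$.
\end{enumerate}
\end{lemma}

By (ii), an upper or lower bound on $\Theta^\cS_{A_i}(0,r)$ that holds on an open interval of radii passes to the limit. We use this often.

We normalize $m$-uniform measures so that $\mu(B(x,r))=\omega_mr^m$, where $\omega_m$ is the volume of the unit ball in $\RR^m$. Then $\mu=\cH^m\res\spt\mu$; see \cite{KiP}. By uniqueness of Laplace transforms, normalized uniformity is equivalent to
\begin{equation}\label{e:gauss}\pi^{-m/2}\eps^m\int e^{-\eps^2|z-x|^2}\,d\mu(z)=1\quad\text{for all }x\in\spt\mu,\ \eps>0.\end{equation}
A nonzero weak limit of normalized $m$-uniform measures is again such a measure, and the supports converge. Thus $\cU(n,m)$ is a closed local approximation class, and $X-x\in\cU(n,m)$ whenever $x\in X\in\cU(n,m)$. We call $\mu$ \emph{conical} if its support is invariant under dilations about $0$.

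\begin{theorem}[Preiss \cite{Preiss}; see also \cite{DeLellis}] \label{t:P} Let $\mu$ be a normalized $m$-uniform measure on $\RR^n$.
\begin{enumerate}[(i)]
\item For $x\in\spt\mu$, the measures $r^{-m}\mu(x+r\,\cdot)$ converge to conical $m$-uniform measures as $r\downarrow0$ and as $r\uparrow\infty$. The latter limit $\lambda$, the tangent at infinity, is the same for all $x\in\RR^n$.
\item If $m=2$, then $\mu$ is flat. In general there is $\eps_0(n,m)>0$ such that $\mu$ is flat whenever $\int_{B(0,1)}\dist(z,E)^2\,d\lambda\leq\eps_0$ for some $E\in\cG(n,m)$.
\item If $0\in\spt\mu$ and $f$ is a homogeneous polynomial of degree $k$, then
$$\eps^m\int f(\eps z)e^{-\eps^2|z|^2}\,d\mu(z)$$
has an asymptotic expansion to all orders, as $\eps\downarrow0$, in the powers $\eps^j$ with $j\geq0$ and $j\equiv k\pmod2$.
\end{enumerate}
\end{theorem}

Part (iii) is \cite[Theorem 3.6(1)]{Preiss} with $s=\eps^2$. That theorem expands the moment form $b_{k,s}$ in integer powers $s^i$ with $2i\geq k$, and the integral above is a fixed linear functional of $\eps^{-k}b_{k,s}$.

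\begin{theorem}[Nimer \cite{Nimer1,Nimer3}] \label{t:N} If $\lambda$ is a conical 3-uniform measure, then $\Omega=\spt\lambda\cap S^{n-1}$ is a finite disjoint union of round 2-spheres, and $\cH^2(\Omega\cap B(x,r))=\pi r^2$ for all $x\in\Omega$ and $0<r\leq2$.
\end{theorem}

Since $|x-z|^2=2-2\ip xz$ on $S^{n-1}$, the last assertion says that
\begin{equation}\label{e:arch}\text{for each $x\in\Omega$, the map $\ip x\cdot$ sends $\cH^2\res\Omega$ to $2\pi\,d\eta$ on $[-1,1]$.}\end{equation}

\section{Conical 3-uniform measures}

We use Archimedes' theorem in the following form. Consider a round 2-sphere with center $c$ and radius $\rho$, parallel to a 3-dimensional subspace with orthogonal projection $\Pi$. Then $\ip x\cdot$ sends its area measure to the uniform distribution of mass $4\pi\rho^2$ on the interval $\ip xc+\rho|\Pi x|\,[-1,1]$.

\begin{theorem}[conical case] \label{t:cone} The supports of conical 3-uniform measures on $\RR^n$ are exactly the rotations of the cones $C_T$.
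\end{theorem}

\begin{proof} If $T$ is distance symmetric, then Archimedes' theorem gives \eqref{e:arch} for $\Omega=C_T\cap S^{n-1}$. Integrating in polar coordinates, we see that balls centered on $C_T$ have the same measure as balls in $\RR^3$. This direction is due to Nimer.

Conversely, let $\Omega=S_1\cup\dots\cup S_N$ be as in Theorem \ref{t:N}. Let $S_j$ have center $c_j$, radius $\rho_j$, and direction space $E_j$, with orthogonal projection $\Pi_j$. Let $\Psi$ be the entire function with $\Psi(t^2)=t^{-1}\sinh t$, and put $q_j(x)=\ip{\Pi_jx}{\Pi_jx}$. Taking Laplace transforms in \eqref{e:arch} gives
\begin{equation}\label{e:lap}\sum_{j=1}^N\rho_j^2\,e^{\tau\ip x{c_j}}\,\Psi\big(\tau^2\rho_j^2q_j(x)\big)=\Psi(\tau^2)\quad\text{for all }x\in\Omega,\ \tau\in\mathbb{C}.\end{equation}
Extend the inner product bilinearly to $\mathbb{C}^n$. By analytic continuation, \eqref{e:lap} holds on the complexified sphere $\{c_i+\rho_i\omega:\omega\in E_i\otimes\mathbb{C},\ \ip\omega\omega=1\}$. If $e_1,e_2,e_3$ is an orthonormal basis of $E_i$ and $e=e_1+\sqrt{-1}\,e_2$, then this sphere contains the line
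$$x(\zeta)=c_i+\rho_ie_3+\zeta e\qquad(\zeta\in\mathbb{C}).$$

We claim that no $q_j$ vanishes on this line. Suppose that $J=\{j:q_j(x)=0\}$ is nonempty at some $x=x(\zeta)$, and multiply \eqref{e:lap} by $\tau$. The right side and the terms with $j\notin J$ become linear combinations of exponentials $e^{a\tau}$. The other terms become $\rho_j^2\tau e^{\tau\ip x{c_j}}$. The functions $e^{a\tau}$ and $\tau e^{b\tau}$ are linearly independent, so $\sum_{j\in J}\rho_j^2e^{\tau\ip x{c_j}}\equiv0$. This is false at $\tau=0$.

Hence each polynomial $q_j(x(\zeta))$ is constant. For fixed $\tau\neq0$, equation \eqref{e:lap} now says that $\sum_jC_j(\tau)e^{\tau\zeta\ip e{c_j}}$ is independent of $\zeta$, where $C_j(\tau)\to\rho_j^2$ as $\tau\to0$. For each $b\neq0$, the sum of $C_j(\tau)$ over $\{j:\ip e{c_j}=b\}$ must therefore vanish. Letting $\tau\to0$ shows that this index set is empty. As the basis was arbitrary, $c_j\perp E_i$ for all $i$ and $j$.

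Now take $x=c_i+\rho_i\omega\in S_i$. The image of $\cH^2\res S_j$ under $\ip x\cdot$ has mass $4\pi\rho_j^2$ and is carried by an interval of length $2\rho_i\rho_j|\Pi_j\omega|$. By \eqref{e:arch} its density is at most $2\pi$, so $\rho_j\leq\rho_i|\Pi_j\omega|\leq\rho_i$. Exchanging $i$ and $j$, we find that all the radii are equal and all the $E_j$ coincide. After a rotation, $E_j=\RR^3\times\{0\}$. The total area is $4\pi$, so $\rho_j^2=1/N$.

Write $c_j=(0,t_j)/\sqrt N$, so that $|t_j|^2=N-1$. For fixed $i$, each of the $N$ intervals $N^{-1}(\ip{t_i}{t_j}+[-1,1])$ carries density $2\pi$, so these intervals tile $[-1,1]$. The numbers $\ip{t_i}{t_j}$ are thus $N-1,N-3,\dots,1-N$ in some order, and $T=\{t_j\}$ is distance symmetric.
\end{proof}

\begin{lemma}[finiteness] \label{l:finite} Up to rotation, $\RR^{n-3}$ contains only finitely many distance symmetric sets.
\end{lemma}

\begin{proof} For given $N$ there are finitely many possible Gram matrices, so it is enough to bound $N$. Dilating the sphere in \eqref{e:arch} by $\sqrt N$ shows that $\cH^2\res(S^2\times(T-t_1))$ gives mass $\pi r^2$ to each ball of radius $r\leq2\sqrt N$ centered on its support. If $N$ were unbounded, a sequence of these measures would converge weakly to a 2-uniform measure whose support contains $S^2\times\{0\}$. This contradicts Theorem \ref{t:P}(ii).
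\end{proof}

\section{Moments at infinity and the linearized equation}

Throughout \S\S4--5, $\mu$ is a normalized nonflat 3-uniform measure with support $\Sigma$. We do not assume that $0\in\Sigma$. By Theorems \ref{t:P} and \ref{t:cone}, we may assume that the tangent of $\mu$ at infinity is $\cH^3\res C_T$ with $N=\#T\geq2$.

Put $U=\operatorname{span}T$ and $W=\RR^3\times U$, and write $z=z_W+w(z)$ with $z_W\in W$ and $w(z)\in W^\perp$. Let $\cP$ be the space of real polynomials on $\RR^n$. Let $\cP_W$ consist of those that depend only on $z_W$, and let $\cI$ be the ideal generated by the components of $w$. Let $\sigma$ be the area measure, normalized to have mass one, on
$$\Omega=C_T\cap S^{n-1}=S_1\cup\dots\cup S_N,\qquad S_i=\{(\omega,t_i)/\sqrt N:\omega\in S^2\}.$$

\begin{definition}[layers] \label{d:layers} Put $g_{ij}=\ip{t_i}{t_j}$. For $0\leq d\leq N-1$, let $\pi_d(i)$ be the unique $j$ with $g_{ij}=N-1-2d$. For $x=(\omega,t_i)/\sqrt N$ and $z=(\omega',t_j)/\sqrt N$, write
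$$u=\ip\omega{\omega'},\qquad\eta=\ip xz=(u+g_{ij})/N.$$
If $j=\pi_d(i)$, then $\eta$ ranges over the \emph{$d$th layer} $[\eta_{d+1},\eta_d]$, where $\eta_d=1-2d/N$. The upper end of the layer corresponds to $u=1$ and the lower end to $u=-1$.
\end{definition}

Each $\pi_d$ is an involution, and $\pi_{N-1}$ sends $t_i$ to $-t_i$. So $N$ is even, $\Omega=-\Omega$, and $\eta_{N/2}=0$. The vectors in $W$ normal to $\Omega$ at $x=(\omega,t_i)/\sqrt N$ are those of the form $v=\sqrt N(a\omega,b)$ with $a\in\RR$ and $b\in U$. For such a vector and for $z\in S_j$,
\begin{equation}\label{e:normal}\ip vz=au+\ip{t_j}b.\end{equation}

For $\eps>0$ and for even integers $a$, define
$$\EE_\eps(f)=\pi^{-3/2}\eps^3\int f(\eps z)e^{-\eps^2|z|^2}\,d\mu(z),\qquad c_a=\frac{\Gamma((a+3)/2)}{\Gamma(3/2)}.$$
Each $c_a$ is finite and nonzero, and $2c_{a+2}=(a+3)c_a$.

\begin{lemma}[expansion] \label{l:exp} There are linear functionals $\ell_0,\ell_1,\dots$ on $\cP$ such that, for homogeneous $f$ of degree $k$, we have $\ell_j(f)=0$ when $j\not\equiv k\pmod2$ and
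$$\EE_\eps(f)\sim\sum_{j\equiv k\ (2)}c_{k-j}\,\ell_j(f)\,\eps^j\quad\text{as }\eps\downarrow0.$$
Moreover, $\ell_0(f)=\int f\,d\sigma$, and $\ell_j(f)$ depends only on $f|_{S^{n-1}}$. If $\ell_j^\tau$ are the functionals of the translate of $\mu$ with support $\Sigma-\tau$, then for homogeneous $f$ of odd degree $k$,
\begin{equation}\label{e:trans}\ell_1^\tau(f)=\ell_1(f)+\int\big((k+2)\ip\tau xf(x)-\partial_\tau f(x)\big)\,d\sigma(x).\end{equation}
\end{lemma}

\begin{proof} When $0\in\Sigma$, the expansion is Theorem \ref{t:P}(iii). For a translate we have
$$\EE^\tau_\eps(f)=\EE_\eps\big(f(\cdot-\eps\tau)\,e^{2\eps\ip\tau\cdot-\eps^2|\tau|^2}\big).$$
Expand the argument of $\EE_\eps$ in powers of $\eps$. The coefficient of $\eps^a$ is a polynomial of parity $k+a$. The remainders are controlled because $\mu(B(0,r))\leq Cr^3$. Hence the expansion holds for every choice of origin. The formula for $\ell_0$ follows from convergence to the tangent at infinity and polar coordinates. The coefficient of $\eps$ gives \eqref{e:trans}.

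Finally, $\eps\,\partial_\eps\EE_\eps(f)=(k+3)\EE_\eps(f)-2\EE_\eps(|z|^2f)$. The right side has an asymptotic expansion, so the expansion of $\EE_\eps(f)$ may be differentiated termwise. This gives $2c_{k+2-j}\ell_j(|z|^2f)=(k+3-j)c_{k-j}\ell_j(f)$, that is, $\ell_j(|z|^2f)=\ell_j(f)$. Thus $\ell_j$ vanishes on multiples of $|z|^2-1$, which are the polynomials that vanish on $S^{n-1}$.
\end{proof}

For $q\geq1$ and $0\leq j\leq2q$, define a homogeneous polynomial of degree $k=2q-j$ by
$$P_{q,j}(x)=\frac{2^k}{k!}\,c_{k-j}\,\ell_j\big(\ip x\cdot^k\big),$$
and put $A_q=P_{q,0}-1/q!\in\cP_W$. By \eqref{e:arch}, $A_q$ vanishes on $\Omega$. For $x\in\Sigma$, \eqref{e:gauss} says that $\EE_\eps(e^{2\eps\ip x\cdot})=e^{\eps^2|x|^2}$. Comparing coefficients of $\eps^{2q}$, we recover Preiss' equations
\begin{equation}\label{e:poly}\sum_{j=0}^{2q}P_{q,j}(x)=\frac{|x|^{2q}}{q!}\quad\text{for all }x\in\Sigma.\end{equation}
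For a homogeneous polynomial $g$, it follows that $\sum_j\eps^j\EE_\eps(gP_{q,j})=\EE_\eps(g|z|^{2q})/q!$. Consider the coefficient of $\eps^\kappa$, where $1\leq\kappa\leq2q$. Its terms all vanish unless $\deg g\equiv\kappa\pmod2$, and in that case they all carry the factor $c_{\deg g+2q-\kappa}$. Therefore
\begin{equation}\label{e:weak}\ell_\kappa(gA_q)+\sum_{j=1}^\kappa\ell_{\kappa-j}(gP_{q,j})=0\quad\text{for all }g\in\cP.\end{equation}

\begin{lemma}[transversality] \label{l:transv} There are $q_0$ and $C$ such that $\dist(y,\Omega)\leq C\sum_{q\leq q_0}|A_q(y)|$ for all $y\in W$ sufficiently close to $\Omega$.
\end{lemma}

\begin{proof} For $x\in\Omega$ and a normal vector $v\in W$ at $x$,
\begin{equation}\label{e:grad}\ip{\nabla A_q(x)}v=\frac{2^{2q}c_{2q}}{(2q-1)!}\int\eta^{2q-1}\ip vz\,d\sigma(z).\end{equation}
By \eqref{e:normal}, $\ip vz$ is a function of $\eta$ alone, and this function is odd. If \eqref{e:grad} vanishes for all $q$, then the function vanishes, and so $v=0$. Compactness of the unit normal bundle and Taylor's theorem finish the proof.
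\end{proof}

We shall argue by induction on the following condition, which is vacuous when $\kappa=1$:
\begin{equation}\tag{$H_\kappa$}\ell_j\text{ vanishes on }\cP_W\text{ for all }1\leq j<\kappa.\end{equation}
For $z\neq0$, write $\hat z=z/|z|$.

\begin{lemma}[decay] \label{l:decay} Assume $(H_\kappa)$. For $z\in\Sigma$ with $|z|$ large,
$$\dist(\hat z_W,\Omega)\leq C|z|^{-\kappa}\quad\text{and}\quad|w(\hat z)|\leq C|z|^{-\kappa/2}.$$
If $\kappa\geq3$, then $\Sigma\subseteq W$.
\end{lemma}

\begin{proof} For $0\leq j<\kappa$ we have $\ell_j(|w|^2)=\ell_j(1-|z_W|^2)=0$, so $\EE_\eps(|w|^2)=O(\eps^\kappa)$. By the Cauchy--Schwarz inequality, $\ell_j$ vanishes on $\cI$ for $j<\kappa/2$. Now expand the powers of $\ip xz=\ip{x_W}{z_W}+\ip{w(x)}{w(z)}$ in the definition of $P_{q,j}$. For $1\leq j<\kappa$, we find that $P_{q,j}\in\cI$, and that $P_{q,j}=0$ if also $j<\kappa/2$. Dividing \eqref{e:poly} by $|z|^{2q}$, we get
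$$|A_q(\hat z_W)|\leq C_q\big(|z|^{-\kappa/2}|w(\hat z)|+|z|^{-\kappa}\big)\quad\text{for }z\in\Sigma,\ |z|\geq1.$$
Put $\nu=\dist(\hat z_W,\Omega)$. Then $\nu\to0$ as $|z|\to\infty$, because $\eps\Sigma\to C_T$. Also $|w(\hat z)|^2=1-|\hat z_W|^2\leq2\nu$. Lemma \ref{l:transv} gives $\nu\leq C(|z|^{-\kappa/2}\nu^{1/2}+|z|^{-\kappa})$, and both estimates follow.

If $\kappa\geq3$, then $|w(z)|\leq C|z|^{-1/2}$ for large $z\in\Sigma$. So $|w|^8$ is $\mu$-integrable, and
$$\EE_\eps(|w|^8)=\pi^{-3/2}\eps^{11}\Big(\int|w|^8\,d\mu+o(1)\Big).$$
The expansion of the left side contains only even powers of $\eps$. Hence the integral is zero.
\end{proof}

\begin{lemma}[representation] \label{l:rep} Assume $(H_\kappa)$. There are a bounded measurable normal field $V:\Omega\to W$ with $V(-x)=(-1)^{\kappa+1}V(x)$, and a linear functional $h$ on the restrictions of polynomials to $\Omega$, such that
\begin{equation}\label{e:rep}\ell_\kappa(f)=\int\ip{\nabla f}V\,d\sigma+h(f|_\Omega)\quad\text{for all }f\in\cP_W.\end{equation}
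If $\kappa=2$, there is also a bounded even measurable map $\bar w:\Omega\to W^\perp$ such that
\begin{equation}\label{e:wbar}\ell_1(f\ip we)=\int f\ip{\bar w}e\,d\sigma\quad\text{for all }f\in\cP,\ e\in W^\perp.\end{equation}
\end{lemma}

\begin{proof} Let $f\in\cP_W$ vanish on $\Omega$ and have the parity of $\kappa$. Multiplying its terms by powers of $|z|^2$, we obtain a homogeneous polynomial $\tilde f$ of degree $k>\kappa$, with $k\equiv\kappa\pmod2$, that agrees with $f$ on $S^{n-1}$. By Lemma \ref{l:decay},
$$|\tilde f(z)|=|z|^k|f(\hat z_W)|\leq C|z|^{k-\kappa}\big(|\nabla f(\hat z)|+o(1)\big)\quad\text{as }z\to\infty\text{ in }\Sigma,$$
with $C$ independent of $f$. Convergence to the tangent at infinity now gives
$$c_{k-\kappa}|\ell_\kappa(f)|=\lim_{\eps\downarrow0}\eps^{-\kappa}|\EE_\eps(\tilde f)|\leq Cc_{k-\kappa}\int|\nabla f|\,d\sigma.$$
Since $\Omega=-\Omega$, the bound $|\ell_\kappa(f)|\leq C\int|\nabla f|\,d\sigma$ extends to all $f\in\cP_W$ that vanish on $\Omega$, by passing to the part of $f$ with the parity of $\kappa$. The gradients of these polynomials are normal fields. By the Hahn--Banach theorem there is a bounded normal field $V$ with $\ell_\kappa(f)=\int\ip{\nabla f}V\,d\sigma$ for all such $f$. We may symmetrize $V$ so that it has the stated parity. Then \eqref{e:rep} defines $h$.

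If $\kappa=2$, then $w$ is bounded on $\Sigma$ by Lemma \ref{l:decay}. For homogeneous $f$ of even degree, we get $|\EE_\eps(f\ip we)|\leq C\eps|e|\,\EE_\eps(|f|)$, and hence $|\ell_1(f\ip we)|\leq C|e|\int|f|\,d\sigma$. This bound extends to all $f\in\cP$ by homogenizing the even part, and duality gives \eqref{e:wbar}.
\end{proof}

Note that $h$ vanishes on polynomials whose parity is opposite to that of $\kappa$. We set $\bar w=0$ when $\kappa\neq2$, and define
$$R_\kappa(k)=\frac{(k+\kappa+1)(k+\kappa-1)\cdots(k-\kappa+3)}{(k+1)(k+2)\cdots(k+\kappa-1)}.$$
There are $\kappa$ factors in the numerator and $\kappa-1$ in the denominator. In particular, $R_1(k)=k+2$ and $R_2(k)=k+3$.

\begin{lemma}[linearized equation] \label{l:lin} Assume $(H_\kappa)$, and let $V,h,\bar w$ be any objects as in Lemma \ref{l:rep}. For $\sigma$-a.e.\ $x\in\Omega$ and all integers $k\geq0$,
\begin{equation}\label{e:lin}\begin{split}
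k\int\eta^{k-1}\ip x{V(z)}\,d\sigma(z)+h\big(\ip x\cdot^k\big)&+R_\kappa(k)\int\eta^{k+\kappa-1}\ip z{V(x)}\,d\sigma(z)\\
&+(k+1)\int\eta^k\ip{\bar w(x)}{\bar w(z)}\,d\sigma(z)=0.
\end{split}\end{equation}
\end{lemma}

\begin{proof} If $k\not\equiv\kappa\pmod2$, every term vanishes by the symmetry $z\mapsto-z$. Otherwise put $2q=k+\kappa$ and apply \eqref{e:weak} with $g\in\cP_W$. Since $A_q$ vanishes on $\Omega$, the first term is $\int g\ip{\nabla A_q}V\,d\sigma$, and the integrand is given by \eqref{e:grad}. The term $j=\kappa$ is $\int gP_{q,\kappa}\,d\sigma$, and for $x\in\Omega$,
$$P_{q,\kappa}(x)=\frac{2^k}{k!}c_{k-\kappa}\Big(k\int\eta^{k-1}\ip x{V(z)}\,d\sigma(z)+h\big(\ip x\cdot^k\big)\Big).$$
If $\kappa=1$, there are no other terms. If $\kappa\geq3$, then $\Sigma\subseteq W$, so $\ell_1,\dots,\ell_{\kappa-1}$ vanish on all of $\cP$ and the other terms are zero. If $\kappa=2$, then $(H_2)$ and two applications of \eqref{e:wbar} give
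$$\ell_1(gP_{q,1})=\frac{2^{k+1}}{k!}c_k\iint g(x)\,\eta^k\ip{\bar w(x)}{\bar w(z)}\,d\sigma(z)\,d\sigma(x).$$
Divide by $2^kc_{k-\kappa}/k!$ and use the density of polynomials in $C(\Omega)$. The coefficients are as stated, because
$$\frac{2^\kappa\,k!\,c_{k+\kappa}}{(k+\kappa-1)!\,c_{k-\kappa}}=R_\kappa(k)\quad\text{and}\quad\frac{2c_k}{c_{k-2}}=k+1.\qedhere$$
\end{proof}

\section{Rigidity of 3-uniform measures}

We solve \eqref{e:lin} by separating variables. Assume $(H_\kappa)$, and write $V(x)=\sqrt N(\mathbf a_i(\omega)\omega,\mathbf b_i(\omega))$ on $S_i$. Fix a real spherical harmonic $\psi$ of degree $l$ on $S^2$. Let $a_i\in\RR$ and $b_i\in U$ be the means over $S^2$ of $\mathbf a_i\psi$ and $\mathbf b_i\psi$, and put
$$h_i=N\,h(\psi\mathbf 1_{S_i}),\qquad B_{ij}=\ip{t_i}{b_j}.$$
The functions $\psi\mathbf 1_{S_i}$ are restrictions of polynomials, and as $\psi$ and $i$ vary they span all such restrictions. Thus $V$ and $h$ vanish if all these coefficients do.

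Let $L_l$ be the Legendre polynomial with $L_l(1)=1$. For fixed $i$, define functions of $\eta\in[-1,1]$ as follows. On the $d$th layer, with $j=\pi_d(i)$ and $u=N\eta-g_{ij}$, let
$$F=(a_ju+B_{ij})L_l(u),\qquad G=a_iu+B_{ji},\qquad H=h_jL_l(u).$$
Extend these functions by zero to $\RR$. Multiply \eqref{e:lin} by $\psi(\omega)$ and average over $x\in S_i$. If $\bar w=0$, then \eqref{e:normal} and the Funk--Hecke formula yield
\begin{equation}\label{e:1d}\int_{-1}^1\big(k\eta^{k-1}F+\eta^kH+R_\kappa(k)\eta^{k+\kappa-1}G\big)\,d\eta=0\quad\text{for all }k\geq0.\end{equation}
By the parities of $V$ and $h$, the integrand is even when $k\equiv\kappa\pmod2$. For such $k$ we may therefore integrate over $[0,1]$ instead.

\begin{lemma}[the first layer] \label{l:first} If $\bar w=0$, then for every $\psi$ and $i$,
$$B_{ii}=-a_i,\qquad h_i=2Na_i,\qquad\kappa(\kappa-1)a_i=0.$$
\end{lemma}

\begin{proof} Let $k\to\infty$ in \eqref{e:1d} with $k\equiv\kappa\pmod2$. Since $R_\kappa(k)/k\to1$, we get $F(1)+G(1)=0$, that is, $B_{ii}=-a_i$. Put $s=1-\eta$ and $p=NL_l'(1)$. Near $\eta=1$ we then have
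$$F=-Na_is\,(1-ps+O(s^2)),\qquad G=-Na_is,\qquad H=h_i(1-ps+O(s^2)).$$
We use the formulas $\int_0^1\eta^ks^j\,d\eta=j!/((k+1)\cdots(k+j+1))$ and
$$\frac{(k+1)R_\kappa(k)}{(k+\kappa)(k+\kappa+1)}=1-\frac{\kappa(\kappa-1)}{2k}+O(k^{-2}).$$
The other layers in $[0,1]$ contribute exponentially small terms. After multiplication by $k+1$, equation \eqref{e:1d} becomes
$$-Na_i\Big(1-\frac{2p}k\Big)+h_i\Big(1-\frac pk\Big)-Na_i\Big(1-\frac{\kappa(\kappa-1)}{2k}\Big)=O(k^{-2}).$$
The constant term gives $h_i=2Na_i$. The coefficient of $1/k$ then gives $\kappa(\kappa-1)a_i=0$.
\end{proof}

\begin{lemma}[higher orders] \label{l:high} If $\kappa\geq2$, $(H_\kappa)$ holds, and $\bar w=0$, then $(H_{\kappa+1})$ holds.
\end{lemma}

\begin{proof} By Lemma \ref{l:first}, $a_i=h_i=B_{ii}=0$ for all $i$. We show by induction on $d<N/2$ that $B_{ij}=0$ whenever $j=\pi_d(i)$. Suppose this is known for the layers before the $d$th. Then $H=0$, and $F$ and $G$ vanish on $(\eta_d,1]$, where $0<\eta_d<1$. Divide \eqref{e:1d} by $\eta_d^k$ and let $k\to\infty$ with $k\equiv\kappa\pmod2$. We obtain $B_{ij}+\eta_d^\kappa B_{ji}=0$. Since $i=\pi_d(j)$, we also have $B_{ji}+\eta_d^\kappa B_{ij}=0$. Hence $B_{ij}=0$.

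For fixed $j$, the vectors $\pm t_{\pi_d(j)}$ with $d<N/2$ exhaust $T$. So $b_j\in U$ is orthogonal to $T$, and $b_j=0$. Thus $V=0$ and $h=0$, and $\ell_\kappa$ vanishes on $\cP_W$.
\end{proof}

\begin{lemma}[first order] \label{l:one} Some translate of $\mu$ satisfies $(H_2)$.
\end{lemma}

\begin{proof} Take $\kappa=1$. Equation \eqref{e:1d} says that the compactly supported distribution $H+2G-(F+\eta G)'$ annihilates all polynomials. Hence it is zero. It follows that $F+\eta G$ is continuous. Inside a layer we have $d/d\eta=N\,d/du$ and $h_j=2Na_j$, so for all $i$ and $j$ we get the polynomial identity
\begin{equation}\label{e:ode}N(a_ju+B_{ij})L_l'(u)-Na_jL_l(u)=B_{ji}-g_{ij}a_i.\end{equation}

\emph{Case $l\geq2$.} The coefficient of $u^l$ in \eqref{e:ode} gives $(l-1)a_j=0$. Then $B_{ij}L_l'$ is constant, so $B_{ij}=0$. Thus $V$ has no component of degree $l$.

\emph{Case $l=0$.} Take $\psi=1$. Now \eqref{e:ode} reads $\ip{t_j}{b_i-a_it_i}=-Na_j$. So $b_i-a_it_i$ is a vector $\tau'\in U$ independent of $i$, and $a_j=-\ip{t_j}{\tau'}/N$. The degree zero component of $V$ is therefore $\tau_0-\ip{\tau_0}xx$, where $\tau_0=\sqrt N(0,\tau')$.

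\emph{Case $l=1$.} Now \eqref{e:ode} reads $NB_{ij}=B_{ji}-g_{ij}a_i$. Combining this with the same equation for $(j,i)$ gives
$$B_{ji}=-\frac{g_{ij}(Na_j+a_i)}{N^2-1}.$$
At the ends $u=\pm1$ of the layer, where $N\eta=g_{ij}+u$, we compute
$$N(F+\eta G)=Na_j+a_i+(2u+g_{ij})B_{ji}=(Na_j+a_i)\,\frac{N^2(1-\eta^2)}{N^2-1}.$$
Continuity at $\eta_1,\dots,\eta_{N-1}$ forces all the $a_j$ to have a common value $a$. Then $b_j=-at_j/(N-1)$. So the degree one component of $V$ has the form $\ip y\omega(\omega,-t_i/(N-1))$ for some $y\in\RR^3$. This is the normal part of $\tau_1-\ip{\tau_1}xx$, where $\tau_1=\frac N{N-1}(y,0)$.

Altogether, $V$ is the normal part of $\tau-\ip\tau xx$ with $\tau=\tau_0+\tau_1\in W$. Let $f\in\cP_W$ be odd and vanish on $\Omega$, and let $\tilde f$ be a homogeneous polynomial of odd degree that agrees with $f$ on $S^{n-1}$. On $\Omega$ we have $\nabla\tilde f=\nabla f-\ip{\nabla f}xx$. By \eqref{e:trans},
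$$\ell_1^\tau(f)=\int\ip{\nabla f}{V-\tau+\ip\tau xx}\,d\sigma=0.$$
For the translated measure we may thus take $V=0$ in Lemma \ref{l:rep}. Then $h=0$ by Lemma \ref{l:first}, and $(H_2)$ holds.
\end{proof}

It remains to deal with the quadratic term in \eqref{e:lin}.

\begin{lemma}[directions orthogonal to the cone] \label{l:two} Some translate of $\mu$ satisfies $(H_2)$ with $\bar w=0$.
\end{lemma}

\begin{proof} Assume $(H_2)$, as we may by Lemma \ref{l:one}, and take $\kappa=2$. By \eqref{e:trans}, translation by $\tau\in W^\perp$ preserves $(H_2)$ and subtracts $\tau$ from $\int\bar w\,d\sigma$. So we may assume that $\int\bar w\,d\sigma=0$.

Take $\psi=1$, and average $F$, $G$, and $H$ over $i$. Because each $\pi_d$ is an involution, the averages of $F$ and $G$ coincide. We again call this function $G$. It is odd, and on the $d$th layer it has the form $\alpha\eta+\beta_d$ with $\alpha$ independent of $d$. The average of $H$ is a constant $\bar h$ on $[-1,1]$. Let $J(\eta)$ be the conditional expectation of $\ip{\bar w(x)}{\bar w(z)}$ given $\ip xz=\eta$, with respect to $\sigma\otimes\sigma$. It is bounded and even, and we extend it by zero. Integrating \eqref{e:lin} in $x$ gives
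$$\int_{-1}^1\big(k\eta^{k-1}G+\bar h\eta^k+(k+3)\eta^{k+1}G+(k+1)\eta^kJ\big)\,d\eta=0\quad\text{for all }k\geq0.$$
Therefore, in the sense of distributions on $\RR$,
\begin{equation}\label{e:dist}\big((1+\eta^2)G+\eta J\big)'=\bar h\mathbf 1_{[-1,1]}+3\eta G+J.\end{equation}
In particular, $\Phi=(1+\eta^2)G+\eta J$ has a continuous representative on $\RR$.

Inside the $d$th layer, \eqref{e:dist} reduces to $\eta J'=\bar h-\alpha+\beta_d\eta$. Put $D=N/2-1$, so that the $D$th layer is $[0,2/N]$. Since $J$ is bounded on this layer, $\bar h=\alpha$. Hence on the $d$th layer
$$J=p_d+q_du\quad\text{for some constants }p_d,q_d,\quad\text{and}\quad\beta_d=Nq_d.$$
Let $m_i$ and $M_i$ be the means of $\bar w$ and $\bar w\otimes\omega$ over $S_i$. Averaging $J$ and $uJ$ over the layer gives
$$p_d=\frac1N\sum_i\ip{m_i}{m_{\pi_d(i)}},\qquad q_d=\frac3N\sum_i\ip{M_i}{M_{\pi_d(i)}}.$$
By the Cauchy--Schwarz inequality, $|p_d|\leq p_0$ and $|q_d|\leq q_0$.

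Next we use the continuity of $\Phi$. At $\eta=0$ it shows that the odd function $G$ is continuous there, so $q_D=0$. Put $\theta_d=\eta_d/(N(1+\eta_d^2))$. At $\eta_d$, for $1\leq d\leq D$, continuity gives
$$(q_{d-1}-q_d)+\theta_d(p_{d-1}-p_d)=\theta_d(q_{d-1}+q_d).$$
The numbers $\theta_1,\dots,\theta_{D+1}$ are strictly decreasing, are at most $1/(2N)$, and end with $\theta_{D+1}=0$. Summing over $d$ and using summation by parts, we obtain
$$q_0+\sum_{d=1}^D(\theta_d-\theta_{d+1})(p_0-p_d)=\sum_{d=1}^D\theta_d(q_{d-1}+q_d)\leq\frac DN\,q_0\leq\frac{q_0}2.$$
(The sums are empty when $N=2$.) Every term on the left is nonnegative. So $q_0=0$ and $p_d=p_0$ for $d\leq D$, and $J$ is constant on $[-1,1]$. Its mean is $|\int\bar w\,d\sigma|^2=0$, so $J=0$.

Finally, continuity of $\Phi$ at $\eta=1$ gives $0=G(1^-)=\int\ip x{V(x)}\,d\sigma$. Thus
$$\ell_2(|w|^2)=\ell_2(1-|z_W|^2)=-2\int\ip x{V(x)}\,d\sigma=0.$$
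Hence $\EE_\eps(|w|^2)=O(\eps^4)$. By the Cauchy--Schwarz inequality $\ell_1$ vanishes on $\cI$, and so $\bar w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:class}] In view of Theorem \ref{t:cone} and Lemma \ref{l:finite}, it remains to show that a nonflat normalized 3-uniform measure $\mu$ is a translate of its tangent at infinity $\cH^3\res C_T$. Translate $\mu$ as in Lemma \ref{l:two}. Lemma \ref{l:high} and induction give $(H_\kappa)$ for all $\kappa$. By Lemma \ref{l:decay}, $\Sigma\subseteq W$, so $\ell_j=0$ on $\cP$ for all $j\geq1$.

Let $f$ be a homogeneous polynomial of degree $k$ that vanishes on $C_T$. Then $\ell_j(f^2)=0$ for all $j\geq0$, so
$$\int f^2e^{-\eps^2|z|^2}\,d\mu=\pi^{3/2}\eps^{-2k-3}\,\EE_\eps(f^2)\to0\quad\text{as }\eps\downarrow0.$$
Thus $f=0$ on $\Sigma$. Now $C_T$ is the union of the quadric cones $\{(y,st):s^2=|y|^2\}$ over $t\in T$, so it is cut out by homogeneous polynomials. Hence $\Sigma\subseteq C_T$. The measures $\cH^3\res\Sigma$ and $\cH^3\res C_T$ give equal mass to all balls centered at a point of $\Sigma$. Therefore they coincide.
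\end{proof}

\section{Dimension bounds without covering profiles}

The dimension bound in \cite[Theorem 8.6]{BL} assumes a covering estimate that is uniform over the model sets. Compactness lets us replace this by a bound on the Hausdorff dimension of each model, at the cost of an explicit rate. The underlying principle is Furstenberg's: Assouad dimension is attained as the Hausdorff dimension of a limit of blow-ups \cite{Furstenberg,KOR}. We give a direct proof in the style of Falconer's implicit dimension estimates \cite{Falconer}.

\begin{theorem} \label{t:dim} Let $\cS$ be a closed local approximation class whose members have Hausdorff dimension at most $\alpha$. For every $\alpha'>\alpha$ there are $\eps>0$ and $C$ with the following property. If $E\subseteq\RR^n$ satisfies $\beta^\cS_E(x,r)\leq\eps$ for all $x\in E$ and $0<r\leq r_0$, then
$$\cov(E\cap B(x,r),sr)\leq Cs^{-\alpha'}\quad\text{for all }x\in E,\ 0<r\leq r_0,\ 0<s\leq1.$$
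\end{theorem}

\begin{proof} Let $Z\in\cS$. Since $\cH^{\alpha'}(Z)=0$, the compact set $Z\cap B(0,3)$ is covered by finitely many open balls whose radii satisfy $\sum_l(2t_l)^{\alpha'}\leq2^{-\alpha'}$. For some $\eps_Z\in(0,1/2)$, these balls also cover the closed $3\eps_Z$-neighborhood of $Z\cap B(0,3)$. The sets $Z'$ such that $Z'\cap B(0,2)$ lies within distance $\eps_Z$ of $Z$ form a neighborhood of $Z$ in $\CL$. Finitely many of these neighborhoods cover $\cS$. Let $\eps$ be the least of the corresponding $\eps_Z$, and let $t_*$ be the least radius in the corresponding covers.

If $x\in E$ and $r\leq r_0$, then $r^{-1}(E-x)\cap B(0,1)$ lies within $2\eps$ of some $Z'\in\cS$. It is therefore covered by one of our finitely many families of balls. Discard the balls that miss this set, and double and recenter the others. We find that $E\cap B(x,r)$ is covered by balls centered in $E$ with radii $r_l\in[2t_*r,r/2]$ such that $\sum_lr_l^{\alpha'}\leq r^{\alpha'}$.

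Apply the same procedure to every ball of radius greater than $sr$ until none remain. The sum of the $\alpha'$th powers of the radii never increases, and the final radii lie in $[2t_*sr,sr]$. So at most $(2t_*s)^{-\alpha'}$ balls are used.
\end{proof}

\section{Singular sets and further questions}

Fix $3\leq m\leq n-1$, and write $\cU=\cU(n,m)$ and $\cG=\cG(n,m)$. In this section $A$ denotes a closed set that is locally well approximated by $\cU$, and $S=\sing A$.

\subsection{Flat points} By Theorem \ref{t:P} and Lemma \ref{l:BL}(ii), there is $\phi=\phi(n,m)>0$ such that
\begin{equation}\label{e:gap}X\in\cU\ \text{ and }\ \Theta^\cG_X(0,r)\leq\phi\text{ for all large }r\quad\Longrightarrow\quad X\in\cG.\end{equation}
The next lemma and its corollary are variants of \cite[Lemma 6.3 and Theorem 6.2]{BL} and of the connectedness lemmas in \cite{Nimer1,Nimer2}.

\begin{lemma}[flatness passes to smaller scales] \label{l:flat} For each $\gamma\in(0,\phi]$ there is $\Lambda=\Lambda(n,m,\gamma)\geq2$ with the following property. If $x\in A$, $\Theta^\cU_A(x,r')\leq\Lambda^{-2}$ for all $r'\leq r$, and $\Theta^\cG_A(x,r)\leq\gamma/\Lambda$, then $\Theta^\cG_A(x,r')\leq\gamma$ for all $r'\leq r$.
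\end{lemma}

\begin{proof} We claim that there is $\Lambda\geq2$ such that, if $Z\in\CL$ satisfies $\Theta^\cU_Z(0,\Lambda)\leq\Lambda^{-2}$ and $\Theta^\cG_Z(0,\cdot)\leq\gamma$ on $[1,\Lambda]$, then $\Theta^\cG_Z(0,\cdot)\leq\gamma$ on $[1/2,1]$. If not, take a counterexample $Z_i$ for each $\Lambda=i$, and pass to a subsequence with $Z_i\to X$. By Lemma \ref{l:BL}, $X\in\cU$ and $\Theta^\cG_X(0,\cdot)\leq\gamma$ on $(1,\infty)$. So $X$ is a plane by \eqref{e:gap}. Then $\Theta^\cG_{Z_i}(0,\cdot)\to0$ uniformly on $[1/2,1]$, a contradiction.

Under the hypotheses of the lemma, Lemma \ref{l:BL}(i) gives $\Theta^\cG_A(x,\cdot)\leq\gamma$ on $[r/\Lambda,r]$. Repeated use of the claim extends this bound to $(0,r]$.
\end{proof}

\begin{corollary} \label{c:flat} Put $\delta_0=\phi/\Lambda(n,m,\phi)$.
\begin{enumerate}[(i)]
\item For each compact $K\subseteq A$ there is $r_K>0$ such that $\Theta^\cG_A(x,r)\geq\delta_0$ for all $x\in K\cap S$ and $r\leq r_K$. If $A\in\cU$, this holds for all $r>0$.
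\item $S$ is closed, and $\Theta^\cG_A(x,r)\to0$ uniformly on compact subsets of $A\setminus S$ as $r\downarrow0$.
\end{enumerate}
\end{corollary}

\begin{proof} If $\Theta^\cG_A(x,r)\leq\phi$ for all small $r$, then all tangent sets at $x$ are planes by \eqref{e:gap}. Together with Lemma \ref{l:flat}, this proves (i). For (ii), let $x\in A\setminus S$ and $\gamma\in(0,\phi]$. For all small $r$ we have $2\Theta^\cG_A(x,2r)<\gamma/\Lambda$. Fix such an $r$, small enough that the first hypothesis of Lemma \ref{l:flat} holds on $A\cap B(x,1)$. By Lemma \ref{l:BL}(ii), $\Theta^\cG_A(z,r)\leq\gamma/\Lambda$ for all $z\in A$ near $x$. Hence $\Theta^\cG_A(z,r')\leq\gamma$ for these $z$ and all $r'\leq r$. Taking $\gamma=\phi$ shows that $S$ is closed, and a finite covering argument gives the uniform convergence.
\end{proof}

\subsection{Strata} Let $\cK_j$ be the closed class of all cones in $\cU$ that are invariant under translation by some $j$-dimensional subspace $E$. If $j<m$ and $X\in\cK_j$, then $X=E\times X'$. The measure $\cH^m\res X$ is then the product of Lebesgue measure on $E$ with a measure on $X'$, which is $(m-j)$-uniform by \eqref{e:gauss}. So $\cK_{m-2}=\cG$ by Theorem \ref{t:P}(ii). By Theorem \ref{t:cone}, $\cK_{m-3}$ consists of the rotations of the sets $\RR^{m-3}\times C_T$.

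\begin{definition}[quantitative strata; cf.\ \cite{CN}] For a closed set $Z$, and for $0\leq j\leq m-3$, $\delta>0$, and $0<r_0\leq\infty$, let
$$Z^j_{\delta,r_0}=\{x\in Z:\Theta^{\cK_{j+1}}_Z(x,r)\geq\delta\text{ for all }0<r<r_0\}.$$
\end{definition}

By Lemma \ref{l:BL}(ii), these sets are closed, and
\begin{equation}\label{e:usc}Z_i\to X,\quad r_i\to\infty,\quad y_i\in(Z_i)^j_{\delta,r_i},\quad y_i\to y\quad\Longrightarrow\quad y\in X^j_{\delta,\infty}.\end{equation}
The next lemma is Federer's dimension reduction, which was applied to uniform measures in \cite{Nimer1}.

\begin{lemma} \label{l:federer} If $X\in\cU$, then $X^j_{\delta,\infty}$ has Hausdorff dimension at most $j$.
\end{lemma}

\begin{proof} Suppose that $\cH^a(X^j_{\delta,\infty})>0$ for some $a>j$. At $\cH^a$-almost every $y\in X^j_{\delta,\infty}$, the Hausdorff content satisfies $\limsup_{r\downarrow0}r^{-a}\cH^a_\infty(X^j_{\delta,\infty}\cap B(y,r))>0$; see \cite[Theorem 3.6]{Simon}. Let $Y$ be the tangent set of $X$ at such a point $y$. It is a cone in $\cU$ by Theorem \ref{t:P}(i). By \eqref{e:usc}, $0\in Y^j_{\delta,\infty}$, and any open set containing $Y^j_{\delta,\infty}\cap B(0,1)$ contains $r^{-1}(X^j_{\delta,\infty}-y)\cap B(0,1)$ for small $r$. Hence $\cH^a(Y^j_{\delta,\infty})>0$.

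If $X$ is itself a cone, invariant under a subspace $E$ with $\dim E\leq j$, then we may choose $y\notin E$. In that case $Y$ is invariant under $E+\RR y$. After $j+2$ steps we reach a set $Y\in\cK_{j+1}$ with $0\in Y^j_{\delta,\infty}$, which is impossible.
\end{proof}

\begin{theorem}[size of the strata] \label{t:strata} Let $0\leq j\leq m-3$ and $\delta,\gamma>0$. There is $C=C(n,m,\delta,\gamma)$ such that, for every $r_0>0$ and every compact $K\subseteq A^j_{\delta,r_0}$, there is $r_1>0$ with
$$\cov(K\cap B(x,r),sr)\leq Cs^{-j-\gamma}\quad\text{for all }x\in K,\ 0<r\leq r_1,\ 0<s\leq1.$$
\end{theorem}

\begin{proof} Let $\cS$ consist of all $Z\in\CL$ such that $Z\subseteq X^j_{\delta,\infty}$ for some $X\in\cU$. By \eqref{e:usc} and the compactness of $\cU$, this family is closed, and it contains every pseudotangent set of $K$. We may assume that $K$ is nonempty. Then $\cS$ is a local approximation class, and $K$ is locally well approximated by $\cS$ by Lemma \ref{l:BL}(v). Since $\beta^\cS_K\leq\Theta^\cS_K$, the result follows from Lemma \ref{l:federer} and Theorem \ref{t:dim}.
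\end{proof}

\subsection{Proof of Theorem \ref{t:main}} The set $S$ is closed by Corollary \ref{c:flat}.

\emph{Part (i).} Since $\cK_{m-2}=\cG$, Corollary \ref{c:flat}(i) places each compact $K\subseteq S$ inside $A^{m-3}_{\delta_0,r_K}$. Apply Theorem \ref{t:strata}.

\emph{Part (ii).} If no tangent set of $A$ at $x$ lies in $\cK_{m-3}$, then $x\in A^{m-4}_{1/l,1/l}$ for some integer $l$, by Lemma \ref{l:BL}(iv). By Theorem \ref{t:strata}, such points lie in a countable union of compact sets of upper Minkowski dimension at most $m-4$. At any other $x\in S$, some tangent set lies in $\cK_{m-3}$, and it is not a plane by Corollary \ref{c:flat}(i).

\emph{Parts (iii) and (iv).} By Theorem \ref{t:class} and Example \ref{ex:KP}, in these cases every $X\in\cU\setminus\cG$ is a translated cone whose singular set is an affine $(m-3)$-plane. Let $Y=\lim(S-x_i)/r_i$ be a pseudotangent set of $S$. Passing to a subsequence, we may assume that $A_i=(A-x_i)/r_i\to X\in\cU$. By Corollary \ref{c:flat}(i) and \eqref{e:usc},
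\begin{equation}\label{e:incl}0\in Y\subseteq\sing X\in\cG(n,m-3).\end{equation}

Suppose that $m=3$. Then $Y=\{0\}$. At an accumulation point of $S$, some tangent set of $S$ would contain a unit vector, so $S$ is discrete. By \eqref{e:incl} and Theorem \ref{t:class}, each tangent set of $A$ at $x\in S$ is a rotation of some $C_T$ with $\#T\geq2$. These sets form finitely many disjoint compact orbits in $\CL$. The collection of tangent sets at $x$ is connected, since it is the limit set of the continuous path $r\mapsto(A-x)/r$ in a compact metric space. So it lies in a single orbit. This proves (iii).

Suppose that $m=n-1\geq4$. We claim that $Y=\sing X$. If not, there are $y\in\sing X$ and $\rho>0$ such that $B(y,\rho)\cap\sing A_i=\emptyset$ for large $i$. Put
$$M_i=\sup\Big\{\frac{\rho-|z-y|}t:z\in A_i\cap B(y,\rho),\ t>0,\ \Theta^\cG_{A_i}(z,t)\geq\delta_0/4\Big\}.$$
Then $M_i<\infty$ by Corollary \ref{c:flat}(ii). Since $\Theta^\cG_X(y,t)\geq\delta_0$ for all $t>0$, Lemma \ref{l:BL}(ii) shows that $M_i\to\infty$. Choose admissible pairs $(z_i,t_i)$ with $\rho-|z_i-y|\geq M_it_i/2$. Then $t_i\to0$. If $z\in A_i$ and $|z-z_i|\leq M_it_i/4$, then $\rho-|z-y|\geq M_it_i/4$. Hence $\Theta^\cG_{A_i}(z,t)<\delta_0/4$ for all such $z$ and all $t<t_i/4$.

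A subsequence of $(A_i-z_i)/t_i$ converges to a pseudotangent set $X'\in\cU$ of $A$. It is not a plane, because $\Theta^\cG_{X'}(0,2)\geq\delta_0/8$. On the other hand, $\Theta^\cG_{X'}(z,t)\leq\delta_0/4$ for all $z\in X'$ and $t<1/4$, so $X'$ has no singular point by Corollary \ref{c:flat}(i). This contradicts the description of $\cU$, and the claim follows.

Thus every pseudotangent set of $S$ lies in $\cG(n,n-4)$. Part (iv) now follows from Lemma \ref{l:BL}(v) and Reifenberg's topological disk theorem \cite{Reifenberg}. \qed

\subsection{Open problems} Suppose that $\mu(B(x,r))/(\omega_mr^m)=1+O(r^\alpha)$ locally uniformly on $\spt\mu$, for some $\alpha>0$. Then $\spt\mu$ is a $C^{1,\beta}$ submanifold away from its singular set, by \cite{DKT,PTT}. When $m=3$, Theorem \ref{t:main}(iii) shows that the remaining points are isolated and identifies their tangent cones.

\begin{problem} In this situation, is $\spt\mu$ a $C^{1,\beta}$ image of $C_T$ near each singular point? Lewis \cite{Lewis} proved this when $n=4$.
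\end{problem}

The proof of Theorem \ref{t:class} uses the smoothness of $\Omega$ in Lemma \ref{l:transv} and its layered structure in Lemma \ref{l:two}. It does not extend as it stands to cones with a nontrivial spine.

\begin{problem} Let $m\geq4$. If the tangent at infinity of an $m$-uniform measure is supported on $\RR^{m-3}\times C_T$, must the measure be a translate of that tangent? More generally, is every uniform measure a translate of a conical one?
\end{problem}

\begin{problem} For $4\leq m\leq n-2$, is $\sing A$ a topological $(m-3)$-manifold outside a closed set of dimension at most $m-4$?
\end{problem}

\end{document}
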